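\documentclass{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem*{TA}{Theorem}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Embedded eigenvalues]{Embedded eigenvalues for Schr\"odinger equations linearized at a ground state}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the nonlinear Schr\"odinger equation linearized at a ground state has no eigenvalue in the interior of its essential spectrum. This holds in every dimension $n\geq2$ and for every focusing nonlinearity, in particular for all energy subcritical powers. We also show that the statement is false for general smooth nonlinearities in every dimension $n\geq 2$, and for $n=3$ even at an orbitally stable ground state.
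\end{abstract}
\maketitle

\section{Introduction}

This article is about the linearization of the equation
\begin{equation}\label{nls}
i\partial_t\Psi+\Delta\Psi+f(|\Psi|)\,\frac{\Psi}{|\Psi|}=0,\qquad (x,t)\in\R^n\times\R,\quad n\geq2,
\end{equation}
at a standing wave $e^{it}Q(x)$. Other frequencies reduce to this one by scaling. Throughout, $f$ is real valued and, for some $\gamma>0$,
\begin{equation}\label{hypf}
f\in C^1([0,\infty)),\qquad f(0)=0,\qquad |f'(s)|\leq Cs^{\gamma}\quad\text{for }0\leq s\leq1.
\end{equation}
By a \emph{profile} we mean a positive, radial, non-increasing solution of
\begin{equation}\label{profile}
\Delta Q-Q+f(Q)=0
\end{equation}
which tends to zero at infinity. It is well known that then $Q'(r)<0$ for $r=|x|>0$, and that $Q$ and $-Q'$ are asymptotic to a positive multiple of $r^{-(n-1)/2}e^{-r}$.

Writing $\Psi=e^{it}(Q+w_1+iw_2)$ and keeping the linear terms gives
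\begin{equation}\label{lin}
\partial_tw_1=L_-w_2,\qquad \partial_tw_2=-L_+w_1,
\end{equation}
where
\[
L_+=-\Delta+1-f'(Q),\qquad L_-=-\Delta+1-f(Q)/Q.
\]
The linearized operator is $\mathcal H(u,v)=(L_-v,L_+u)$, with domain $H^2(\R^n)\times H^2(\R^n)$. Its essential spectrum is $(-\infty,-1]\cup[1,\infty)$. An \emph{embedded eigenvalue} is a real $\lambda$ with $|\lambda|>1$ for which
\begin{equation}\label{eig}
L_+u=\lambda v,\qquad L_-v=\lambda u
\end{equation}
has a nonzero solution in this domain.

The kernel of $L_+$ contains $\partial_{x_1}Q$, which changes sign, so $L_+$ has a negative eigenvalue. We call a profile a \emph{ground state} if there is only one, counted with multiplicity. As we recall below, this includes the usual solutions of least action.

The question we address is whether a ground state can have embedded eigenvalues. Our main result says that it cannot when the nonlinearity is focusing.

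\begin{theorem}\label{T1}
Let $f$ satisfy \eqref{hypf} and let $Q$ be a ground state. If
\begin{equation}\label{focusing}
f(s)/s\quad\text{is non-decreasing on }(0,Q(0)],
\end{equation}
then $\mathcal H$ has no embedded eigenvalue.
\end{theorem}

No stability assumption is made on $Q$. Condition \eqref{focusing} holds for sums of powers with positive coefficients, for exponential nonlinearities, and for saturated ones such as $as^3/(1+s^2)$, $a>0$. For a single power the profile is unique \cite{Kw}, and we obtain:

\begin{corollary}\label{C1}
Let $n\geq2$, $p>1$ and $(n-2)p<n+2$. The linearization of
\[
i\partial_t\Psi+\Delta\Psi+|\Psi|^{p-1}\Psi=0
\]
at its positive standing wave has no embedded eigenvalue.
\end{corollary}

Part of the argument needs neither \eqref{focusing} nor the condition on $L_+$.

\begin{theorem}\label{T2}
Let $f$ satisfy \eqref{hypf} and let $Q$ be any profile. The eigenspace of an embedded eigenvalue of $\mathcal H$ is one dimensional and consists of radial functions.
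\end{theorem}

The possibility left open by Theorem \ref{T2} does occur, so \eqref{focusing} cannot be dropped from Theorem \ref{T1}.

\begin{theorem}\label{T3}
For every $n\geq2$ there is $f\in C^\infty([0,\infty))$, vanishing near $0$ and with $f'$ bounded, with the following properties.

(a) Equation \eqref{profile} has exactly one profile $Q$. It is a ground state and a solution of least action.

(b) The operator $\mathcal H$ has an eigenvalue $\lambda>1$.

For $n=3$ one can arrange in addition that $\lambda$ is arbitrarily close to $5/4$ and that
\begin{equation}\label{stable}
\ker L_+=\operatorname{span}\{\partial_{x_j}Q\},\qquad \int_{\R^3}Q\,L_+^{-1}Q\,dx<0.
\end{equation}
\end{theorem}

For a ground state, \eqref{stable} is the standard sufficient condition for orbital stability \cite{We}, \cite{GSS}.

\medskip
\underline{Remarks} (i) The absence of embedded eigenvalues is a standing hypothesis in the work on dispersive estimates for \eqref{lin}, on asymptotic stability and on stable manifolds; see for example \cite{BP}, \cite{Cu}, \cite{ES}, \cite{Sc} and the survey \cite{CM}. It has long been expected to hold for ground states. For scalar Schr\"odinger operators the corresponding fact is classical \cite{Ka}, \cite{FH}. Those proofs show that an eigenfunction decays faster than every exponential. This step is not available for \eqref{eig}, where $u-v$ may decay like $e^{-\sqrt{1+\lambda}\,r}$.

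(ii) For $n=1$, the critical and supercritical powers were treated by Perelman \cite{Pe} and by Krieger and Schlag \cite{KS}. Collot, Germain and Pacherie \cite{CGP} then proved the result for general nonlinearities, with no monotonicity condition. Theorem \ref{T3} shows that their theorem is special to one dimension.

For $n\geq2$, Marzuola and Simpson \cite{MS} gave a numerically assisted argument for the cubic equation in $\R^3$, and Asad and Simpson \cite{AS} did so for some further examples. Li and Yang \cite{LY} proved the case $n=p=3$ of Corollary \ref{C1}. We know of no earlier proof for general $n$ and $p$, and of no earlier ground state of an equation \eqref{nls} with an embedded eigenvalue.

(iii) Nothing is claimed about the thresholds $\pm1$. For competing nonlinearities such as $as^3-s^5$, Theorem \ref{T1} applies only to the ground states whose amplitude is small enough for \eqref{focusing} to hold.

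\medskip
The proof of Theorem \ref{T1} resembles the unique continuation argument of Escauriaza, Kenig, Ponce and Vega \cite{EKPV}. They choose a radial exponential weight so that the commutator governing the second time derivative of the weighted mass has a sign. They then integrate in time, use the decay of the solution to control the end point terms, and conclude from the conservation of mass.

For \eqref{lin} the weighted mass is $\int\varphi\,Qw_1\,dx$, and formally
\begin{equation}\label{virial}
\frac{d^2}{dt^2}\int\varphi\,Qw_1\,dx=\int\Gamma\,Qw_1\,dx,\qquad \Gamma=-Q^{-1}L_+L_-(\varphi Q).
\end{equation}
An eigenfunction gives the periodic solution $w_1=u\cos\lambda t$, $w_2=-v\sin\lambda t$, for which \eqref{virial} becomes a stationary identity. Unlike the identity in \cite{EKPV}, it is linear in the solution. The quantity that has a sign is now the mass of the perturbation outside a ball, and only for balls larger than some unknown radius $\rho$. We therefore construct, for every $\rho$, an increasing weight $\varphi$ on $[\rho,\infty)$ for which $\Gamma$ is non-decreasing and the boundary term at $\rho$ is favorable.

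Two ingredients are borrowed. Following signs inward from infinity is the method of \cite{CGP}, and a positivity argument is also used for the non-radial modes in \cite{LY}; Theorem \ref{T2} is in the same spirit. Combining $x\cdot\nabla Q$ with Sturm's theory is familiar from uniqueness proofs such as \cite{Kw}.

We shall use the following existence theorem of Berestycki and Lions \cite{BL} for $n\geq3$, and of Berestycki, Gallou\"et and Kavian \cite{BGK} for $n=2$.

\begin{TA}
Let $f$ satisfy \eqref{hypf} and $|f(s)|\leq C(1+s^p)$ for some $p>1$ with $(n-2)p<n+2$. Put $G(s)=\int_0^{|s|}(f(\sigma)-\sigma)\,d\sigma$ and suppose that $G(s)>0$ for some $s$. Then there is a profile $Q$ which has least action among the nonzero $H^1$ solutions of \eqref{profile}. It minimizes $\int|\nabla w|^2$ among the nonzero $w\in H^1$ with $\int G(w)=\int G(Q)$.
\end{TA}

Since there is a single constraint, $L_+$ is non-negative on a hyperplane, so this $Q$ is a ground state in our sense. Corollary \ref{C1} thus follows from Theorem \ref{T1}.

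Section 2 contains the proofs of Theorems \ref{T1} and \ref{T2}. The example of Theorem \ref{T3} is built in Section 3. The appendix proves the properties of a Bessel function needed there.

\section{Proofs of Theorem \ref{T1} and Theorem \ref{T2}}

Replacing $v$ by $-v$ and taking real or imaginary parts, we may assume in \eqref{eig} that $\lambda>1$ and that $u,v$ are real. By elliptic regularity they belong to $C^1(\R^n)$. We write
\[
\kappa=\sqrt{1+\lambda},\qquad q=-Q'>0.
\]
Differentiating \eqref{profile} with respect to $r$, and with respect to dilations, gives the identities between radial functions
\begin{equation}\label{ids}
L_-Q=0,\qquad L_+q=-\frac{n-1}{r^2}\,q,\qquad L_+(rq)=2\Big(1-\frac{f(Q)}{Q}\Big)Q.
\end{equation}

Two propositions are needed. The first describes eigenfunctions at infinity. It rests on Levinson's theorem \cite[Ch.~3, Theorem 8.1]{CL}: if the constant matrix $A$ has simple eigenvalues $\zeta_j$ with eigenvectors $e_j$, and $B$ is continuous and integrable on $[1,\infty)$, then $X'=(A+B(r))X$ has a basis of solutions of the form $e^{\zeta_jr}(e_j+o(1))$.

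\begin{proposition}\label{P1}
Let $Q$ be a profile and $Y$ a real spherical harmonic. Let $(u(r)Y,v(r)Y)$ be a nonzero real $H^2$ solution of \eqref{eig} with $\lambda>1$. After multiplication by a real constant,
\begin{equation}\label{asym}
\lim_{r\to\infty}r^{(n-1)/2}e^{\kappa r}\,(u,v)=(1,-1),\qquad |u'|+|v'|=O(e^{-\kappa r}).
\end{equation}
With this normalization, $(u,v)$ is determined by $\lambda$ and the degree of $Y$.
\end{proposition}

\begin{proof}
The functions $X_\pm=r^{(n-1)/2}(u\pm v)$ satisfy
\[
X_+''=-(\lambda-1)X_++B_1X_++B_2X_-,\qquad X_-''=\kappa^2X_-+B_3X_++B_4X_-,
\]
with $B_j=O(r^{-2})$. Levinson's theorem applies, with the exponents $\pm i\sqrt{\lambda-1}$ and $\pm\kappa$. The only square integrable combinations of the four basic solutions are the multiples of the one with exponent $-\kappa$. For that solution $e^{\kappa r}(X_+,X_+',X_-,X_-')$ tends to a nonzero multiple of $(0,0,1,-\kappa)$.
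\end{proof}

The second proposition provides the weights.

\begin{proposition}\label{P2}
Assume the hypotheses of Theorem \ref{T1} and let $\rho\geq0$. There is $\psi\in C^1([\rho,\infty))\cap C^2((\rho,\infty))$ such that
\begin{equation}\label{psi}
\psi(\rho)=0,\qquad \psi>0\ \text{ on }(\rho,\infty),\qquad |\psi|+|\psi'|=O(e^{r}),
\end{equation}
and $L_+\psi=\Gamma Q$, where $\Gamma$ is bounded, $C^1$ and non-decreasing.
\end{proposition}

\begin{proof}
By Levinson's theorem, all radial solutions of $L_+y=0$ are $O(e^r)$ at infinity, together with their derivatives. Let $y$ be the one which is regular at the origin, with $y(0)=1$. The operator $L_+$ has exactly one negative eigenvalue, and its eigenfunction is radial. By Sturm's oscillation theorem $y$ has exactly one zero $r_0$. Thus $y>0$ on $[0,r_0)$, $y'(r_0)<0$, and $y<0$ on $(r_0,\infty)$.

Suppose first that $\rho\geq r_0$. Let $\psi$ solve $L_+\psi=0$ with $\psi(\rho)=0$ and $\psi'(\rho)=1$. Since $y$ has no zero in $(\rho,\infty)$, neither has $\psi$, by Sturm's separation theorem. We take $\Gamma=0$.

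Suppose now that $0\leq\rho<r_0$, and put
\[
\zeta=rq,\qquad \Gamma=2-2f(Q)/Q.
\]
By \eqref{ids} we have $L_+\zeta=\Gamma Q$. By \eqref{focusing}, $\Gamma$ is a non-decreasing function of $r$. The Wronskian $W=r^{n-1}(\zeta'y-\zeta y')$ satisfies
\[
W'=-r^{n-1}\,\Gamma\,Q\,y,\qquad W(0)=0,\qquad W(r_0)=-r_0^{n-1}\zeta(r_0)y'(r_0)>0.
\]
Hence $\Gamma(0)<0$. On $(0,r_0)$ the derivative $W'$ is therefore positive at first, and once it is non-positive it stays so. Since $W(r_0)>0$, we get $W>0$ on $(0,r_0]$. So $\zeta/y$ is strictly increasing on $[0,r_0)$. Define
\[
\psi=\zeta-\frac{\zeta(\rho)}{y(\rho)}\,y.
\]
Then $L_+\psi=\Gamma Q$, $\psi(\rho)=0$ and $\psi>0$ on $(\rho,r_0)$. On $[r_0,\infty)$ we have $y\leq0$, so $\psi\geq\zeta>0$.
\end{proof}

The weight associated with $\psi$ is defined on $[\rho,\infty)$ by
\begin{equation}\label{weight}
r^{n-1}Q^2\varphi'(r)=\int_\rho^r\psi\,Q\,s^{n-1}ds,\qquad\varphi(\rho)=0.
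\end{equation}
It is strictly increasing and $L_-(\varphi Q)=-\psi$. Thus $\Gamma$ is the function appearing in \eqref{virial}.

\medskip
\underline{Proof of Theorem \ref{T2}.}
\medskip

The operators $L_\pm$ commute with the decomposition into spherical harmonics. In view of Proposition \ref{P1}, it suffices to exclude a nonzero solution $(u(r)Y,v(r)Y)$ with $Y$ of degree $\ell\geq1$.

Since $Q>0$ and $L_-Q=0$, we have $L_-\geq0$. Normalize $Y$ in $L^2(\mathbb S^{n-1})$. For real $g\in C_0^\infty(0,\infty)$, the second identity in \eqref{ids} gives
\begin{equation}\label{sector}
\langle L_+(gY),gY\rangle=\int_0^\infty\Big(q^2\big|(g/q)'\big|^2+\frac{\ell(\ell+n-2)-(n-1)}{r^2}\,g^2\Big)r^{n-1}dr\geq0.
\end{equation}
By density, the quadratic form of $L_+$ is non-negative on all $H^1$ functions $g(r)Y$.

By \eqref{asym}, $uv<0$ for large $r$. Let $\rho\geq0$ be the least number such that $uv<0$ on $(\rho,\infty)$. If $\rho=0$ or $u(\rho)=0$, then $z=\mathbf 1_{\{r>\rho\}}\,uY$ is in $H^1$. The quadratic form of $L_+$ at $z$ equals
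\[
\lambda\int_\rho^\infty uv\,r^{n-1}dr<0,
\]
which is impossible. Otherwise $v(\rho)=0$, and the same computation with $v$ and $L_-$ is contradictory. \qed

\medskip
\underline{Proof of Theorem \ref{T1}.}
\medskip

Suppose that $\lambda>1$ is an eigenvalue. By Theorem \ref{T2} the eigenfunction $(u,v)$ is radial, and we normalize it by \eqref{asym}. Let
\[
m(r)=\int_r^\infty u\,Q\,s^{n-1}ds.
\]
The argument has three steps.

\smallskip
\underline{Step 1}: There is $\rho\geq0$ such that
\begin{equation}\label{step1}
m(\rho)=0,\qquad m>0\ \text{ on }(\rho,\infty),\qquad \rho^{n-1}u(\rho)\leq0.
\end{equation}

\underline{Proof of step 1}: We have $\lambda\langle u,Q\rangle=\langle v,L_-Q\rangle=0$, which is the conservation of mass for \eqref{lin}. So $m(0)=0$. By \eqref{asym}, $m>0$ for large $r$. Let $\rho$ be the largest zero of $m$. Then $0\leq m'(\rho)=-\rho^{n-1}Q(\rho)u(\rho)$.

\smallskip
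\underline{Step 2}: Let $\psi$, $\Gamma$ and $\varphi$ be given by Proposition \ref{P2} and \eqref{weight} for this $\rho$. Then
\begin{equation}\label{step2}
\int_\rho^\infty\big(\lambda^2\varphi'+\Gamma'\big)\,m\,dr=\rho^{n-1}u(\rho)\,\psi'(\rho).
\end{equation}

\underline{Proof of step 2}: Since $\kappa>1$, \eqref{asym} and \eqref{psi} allow us to apply Green's formula on $(\rho,\infty)$ with no contribution from infinity. As $\psi(\rho)=0$, it reads
\begin{equation}\label{green}
\int_\rho^\infty\big(u\,L_+\psi-\psi\,L_+u\big)\,r^{n-1}dr=\rho^{n-1}u(\rho)\,\psi'(\rho).
\end{equation}
Because $m(\rho)=m(\infty)=0$ and $\Gamma$ is bounded,
\[
\int_\rho^\infty u\,L_+\psi\;r^{n-1}dr=-\int_\rho^\infty\Gamma\,m'\,dr=\int_\rho^\infty\Gamma'\,m\,dr.
\]

Next let $\theta=v/Q$. The equation $L_-v=\lambda u$ says that $(r^{n-1}Q^2\theta')'=\lambda m'$. Both $r^{n-1}Q^2\theta'$ and $m$ vanish at infinity, so
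\[
r^{n-1}Q^2\theta'=\lambda m.
\]
Moreover $\theta=O(e^{-(\kappa-1)r})$, while the right hand side of \eqref{weight} vanishes at $\rho$ and grows at most polynomially. Therefore
\[
-\int_\rho^\infty\psi\,L_+u\;r^{n-1}dr=-\lambda\int_\rho^\infty\theta\,\big(r^{n-1}Q^2\varphi'\big)'dr=\lambda^2\int_\rho^\infty\varphi'\,m\,dr.
\]
Inserting the two expressions in \eqref{green} gives \eqref{step2}.

\smallskip
\underline{Step 3}: There is no such $\lambda$.

\underline{Proof of step 3}: On $(\rho,\infty)$ we have $m>0$, $\varphi'>0$ and $\Gamma'\geq0$. So the left hand side of \eqref{step2} is positive. By \eqref{psi} we have $\psi'(\rho)\geq0$, so by \eqref{step1} the right hand side is non-positive. This contradiction proves the theorem. \qed

\section{Proof of Theorem \ref{T3}}

The profile will be almost constant in a ball, cross a thin layer, and solve $\Delta Q=Q$ outside. The nonlinearity is a regularization, of the kind studied in \cite{BCN}, of a Bernoulli free boundary condition. Its slope above the layer is a free parameter, which we tune so that the eigenfunction emits no radiation.

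Let
\[
K(r)=\int_1^\infty e^{-rt}(t^2-1)^{(n-3)/2}dt,\qquad b=-K'/K.
\]
Up to a constant, $K$ is the decaying radial solution of $\Delta K=K$ in $r>0$. We show in the appendix that
\begin{gather}
b>1,\qquad b'<0,\qquad b(0+)=\infty,\label{b1}\\
(rb)'>0,\qquad \lim_{r\to0}rb(r)=n-2.\label{b2}
\end{gather}
For $n=3$ one has $b(r)=1+1/r$.

Let $\mu_1(R)$ be the first Dirichlet eigenvalue of the ball $B_R$. For $c>-\mu_1(R)$ let $P=P(r;R,c)$ solve
\begin{equation}\label{P}
(-\Delta+c)P=1\ \text{ in }B_R,\qquad P(R)=0.
\end{equation}
The function $1-cP$ is annihilated by $-\Delta+c$ and equals $1$ on the boundary, so it is positive. Hence $\Delta P<0$, and $P'<0$ on $(0,R]$.

\smallskip
\underline{Step 1}: There are $R_0>0$, $\lambda_0>1$, $c_0>-\mu_1(R_0)$ and positive radial functions $u_0,v_0$ in $B_{R_0}$ with the following properties. With $\kappa_0=\sqrt{1+\lambda_0}$ and $\eta=\kappa_0b(\kappa_0R_0)-b(R_0)$,
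\begin{gather}
\kappa_0\,b(\kappa_0R_0)=\frac1{b(R_0)}+\frac{n-1}{R_0},\label{lim1}\\
\begin{gathered}
(-\Delta+c_0)u_0=\lambda_0v_0,\qquad-\Delta v_0=\lambda_0u_0,\\
u_0(R_0)=0,\qquad v_0(R_0)=1,\qquad v_0'(R_0)=-\eta.
\end{gathered}\label{lim2}
\end{gather}

\underline{Proof of step 1}: By \eqref{b1} and \eqref{b2} there is a unique $s_0>0$ with $s_0b(s_0)=n-1$. For each $R_0$, equation \eqref{lim1} has a unique solution $\kappa_0$, and $\kappa_0R_0>s_0$. For small $R_0$ we therefore have $\kappa_0>\sqrt2$, that is $\lambda_0>1$. By \eqref{b2}, $\eta>0$. When $n=3$ we make instead the explicit choice
\begin{equation}\label{n3}
R_0=1,\qquad \kappa_0=3/2,\qquad\lambda_0=5/4,\qquad\eta=1/2.
\end{equation}

Let $T$ be the inverse of $-\Delta$ on radial functions in $B_{R_0}$, with the boundary condition $v'+\eta v=0$. It is compact, positive definite and order preserving. Define $-c_0$ as the lowest eigenvalue of $-\Delta-\lambda_0^2T$ on radial functions with the Dirichlet condition. Then $-c_0<\mu_1(R_0)$.

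If $u$ minimizes the corresponding Rayleigh quotient, so does $|u|$. By the strong maximum principle $|u|>0$ in $B_{R_0}$. So the eigenvalue is simple and has a positive eigenfunction $u_0$. Put $v_0=\lambda_0Tu_0$. Since $\eta v_0(R_0)=-v_0'(R_0)>0$, we may normalize $v_0(R_0)=1$, and \eqref{lim2} holds.

\smallskip
We now define the nonlinearity. Fix $\chi\in C^\infty(\R)$ with $\chi=0$ on $(-\infty,0]$, $\chi=1$ on $[1,\infty)$, $\chi'>0$ on $(0,1)$, and $\chi(\tau)=e^{-1/\tau}$ for small $\tau>0$. Let $\Lambda=b(R_0)>1$. For small $\eps,\delta>0$ and $c$ near $c_0$, put $f(s)=s-N(s)$, where
\begin{equation}\label{N}
N(s)=\chi(\tau)\,s+(1-\chi(\tau))\big(c(s-1)-\eps\big)-\frac{\Lambda^2}{2\delta}\,\chi'(\tau),\qquad \tau=\frac{1-s}{\delta}.
\end{equation}
Then $f$ is smooth, vanishes on $[0,1-\delta]$ and is affine on $[1,\infty)$. Equation \eqref{profile} becomes $\Delta Q=N(Q)$, and
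\[
L_+=-\Delta+N'(Q),\qquad L_-=-\Delta+N(Q)/Q.
\]
We shall first fix $\eps$ small, and then take $\delta$ small depending on $\eps$.

\smallskip
\underline{Step 2}: There is $c$ for which \eqref{profile} has a profile $Q$ such that $\mathcal H$ has an eigenvalue close to $\lambda_0$.

\underline{Proof of step 2}: We construct $Q$ and the eigenfunction together, in three regions. The unknown is
\[
\xi=(R,\lambda,c,u(0),v(0)),\qquad\text{near}\qquad\xi_0=(R_0,\lambda_0,c_0,u_0(0),v_0(0)).
\]

For $r\leq R$ let $Q=1+\eps P$, and let $(u,v)$ be the regular radial solution of
\[
(-\Delta+c)u=\lambda v,\qquad\Big(-\Delta+\frac{\eps(cP-1)}{1+\eps P}\Big)v=\lambda u
\]
with the given values at the origin. These functions solve \eqref{profile} and \eqref{eig} in $B_R$. They depend smoothly on $(\xi,\eps)$, also at $\eps=0$.

In the layer $1\geq Q\geq1-\delta$ we use $q=-Q'$ and the variables
\[
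U=\Big(\frac uq,\ r^{n-1}(u'q-uq'),\ \frac vQ,\ r^{n-1}(v'Q-vQ')\Big).
\]
By \eqref{ids}, the system \eqref{eig} is equivalent to
\begin{equation}\label{U}
\begin{aligned}
U_1'&=\frac{U_2}{r^{n-1}q^2},&\qquad U_2'&=-r^{n-1}\Big(\lambda qQ\,U_3+\frac{n-1}{r^2}\,q^2U_1\Big),\\
U_3'&=\frac{U_4}{r^{n-1}Q^2},&U_4'&=-\lambda r^{n-1}qQ\,U_1.
\end{aligned}
\end{equation}
The large function $N$ does not occur here. Take $\tau\in[0,1]$ as the independent variable, with $Q=1-\delta\tau$. Then
\begin{equation}\label{layer}
\frac{dr}{d\tau}=\frac\delta q,\qquad\frac{d(q^2)}{d\tau}=-2\delta N-2\delta(n-1)\frac qr,\qquad\frac{dU}{d\tau}=\frac\delta q\,U',
\end{equation}
where $U'$ stands for the right hand side of \eqref{U}. The data at $\tau=0$ come from the ball; in particular $q=-\eps P'(R)>0$ there.

By \eqref{N}, $\delta N$ is a smooth function of $(\tau,\delta,c)$, equal to $-\Lambda^2\chi'/2$ at $\delta=0$. So, for fixed $\eps>0$, the solution of \eqref{layer} is smooth in $(\xi,\delta)$ near $\delta=0$. At $\delta=0$, $r$ and $U$ are constant across the layer and $q^2$ increases by $\Lambda^2$.

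Let $R'$ be the value of $r$ at $\tau=1$. For $r\geq R'$ put
\[
Q=(1-\delta)\frac{K(r)}{K(R')},\qquad v=-u=\frac{K(\kappa r)}{K(\kappa R')},\qquad\kappa=\sqrt{1+\lambda}.
\]
These functions solve \eqref{profile} and \eqref{eig} there and decay exponentially. We obtain a profile and an eigenfunction as soon as the values of $q$ and $U$ on the two sides of $R'$ agree. These are five equations for $\xi$.

At $\delta=0$ the exterior values are $q=b(R)$ and $q'=-1-(n-1)b(R)/R$. After multiplication by non-vanishing smooth factors, the five equations become
\begin{equation}\label{match}
\begin{aligned}
b(R)^2&=\Lambda^2+\eps^2P'^2,\\
b(R)\,u&=\eps P',\\
\kappa\,b(\kappa R)\,b(R)-1-(n-1)b(R)/R&=-\eps(u'P'-uP''),\\
v&=1,\\
v'-\eps P'v&=b(R)-\kappa\,b(\kappa R).
\end{aligned}
\end{equation}
Here $P$, $u$, $v$ and their derivatives are the interior functions at $r=R$. This system is smooth at $\eps=0$, where by Step 1 it has the solution $\xi_0$.

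We claim that its Jacobian in $\xi$ at $(\xi_0,0)$ is invertible. Let dots denote a variation in the kernel. The first equation and \eqref{b1} give $\dot R=0$. The third and \eqref{b2} then give $\dot\lambda=0$. The others give $\dot u=\dot v=\dot v'=0$ at $R_0$, where
\[
(-\Delta+c_0)\dot u+\dot c\,u_0=\lambda_0\dot v,\qquad-\Delta\dot v=\lambda_0\dot u.
\]
Hence $\dot v=\lambda_0T\dot u$ and $(-\Delta-\lambda_0^2T+c_0)\dot u=-\dot c\,u_0$. Pairing with $u_0$ shows that $\dot c=0$. By simplicity, $(\dot u,\dot v)$ is a multiple of $(u_0,v_0)$. The multiple is zero because $\dot v(R_0)=0$. This proves the claim.

By the implicit function theorem, for small $\eps>0$ the system \eqref{match} has a solution $\xi_\eps=(R_\eps,\lambda_\eps,c_\eps,\dots)$ with invertible Jacobian, and $\xi_\eps\to\xi_0$ as $\eps\to0$. Fix such an $\eps$. A second application, now in $\delta$, solves the five matching equations for all small $\delta>0$, with $\xi\to\xi_\eps$ as $\delta\to0$. This proves Step 2, and part (b) of the theorem.

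\smallskip
\underline{Step 3}: With $c=c(\delta)$ as in Step 2, $Q$ is the only profile.

\underline{Proof of step 3}: For each small $\delta$ let $\widetilde Q$ be any profile, and write $\tilde q=-\widetilde Q'$ and $\tau=(1-\widetilde Q)/\delta$. The equation $\Delta\widetilde Q=\widetilde Q$ has no positive decaying solution in $\R^n$, so $\widetilde Q(0)>1-\delta$. Let $S\geq0$ and $S'$ be the radii of the balls $\{\widetilde Q>1\}$ and $\{\widetilde Q>1-\delta\}$. Outside $B_{S'}$ the profile is a multiple of $K$, so
\begin{equation}\label{exit}
\tilde q(S')=(1-\delta)\,b(S')>1-\delta.
\end{equation}
If $S>0$, then $(\widetilde Q-1)/\eps$ is a positive solution of \eqref{P} in $B_S$. Hence $c>-\mu_1(S)$ and $\widetilde Q=1+\eps P(\cdot\,;S,c)$ there. For $S\leq r_1\leq r_2\leq S'$, multiplying the equation by $\tilde q$ and integrating gives
\begin{equation}\label{energy}
\tilde q(r_2)^2-\tilde q(r_1)^2=\Lambda^2\big(\chi(\tau(r_2))-\chi(\tau(r_1))\big)-2(n-1)\int_{r_1}^{r_2}\frac{\tilde q^2}{r}\,dr+O(\delta).
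\end{equation}

We first show that $S'-S\to0$ as $\delta\to0$. Choose $\tau_*\in(0,1)$ with $\Lambda^2(1-\chi(\tau_*))=1/2$. Where $\tau_*\leq\tau\leq1$, \eqref{exit} and \eqref{energy} give $\tilde q\geq1/2$. On $(0,\tau_*]$ the ratio $\chi'/\chi$ has a positive lower bound, so $N\leq-\eps/2$ there for small $\delta$. Integrating $(r^{n-1}\tilde q)'=-r^{n-1}N$ from $S$, we get $\tilde q\geq\eps(r-S)/(2n)$ where $0\leq\tau\leq\tau_*$. Since $\int_S^{S'}\tilde q\,dr\leq\delta$, the two lower bounds give $S'-S\to0$.

If $S\to0$ along a sequence, then $\tilde q(S)\to0$, and $\tilde q(S')$ is bounded by \eqref{energy}. This contradicts \eqref{exit}, because $b(0+)=\infty$. So $S$ is bounded away from zero. By \eqref{energy}, $\tilde q\leq C(1+\tilde q(S))$ in the layer, so the integral in \eqref{energy} is $O(\delta(1+\tilde q(S)))$. Thus
\[
(1-\delta)^2\,b(S')^2=\Lambda^2+\tilde q(S)^2+O\big(\delta(1+\tilde q(S))\big).
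\]
Since $b$ is strictly decreasing, $\limsup S\leq R_0$. Every limit point of $S$ then solves the first equation of \eqref{match} with $c=c_\eps$.

For $c$ near $c_0$, $P'(R;R,c)$ is bounded on $0<R\leq R_0$. So all roots of that equation in $(0,R_0]$ are within $O(\eps^2)$ of $R_0$. For small $\eps$ there is only one, namely $R_\eps$, and it is simple. Hence $S\to R_\eps$.

Finally, the matching equation for $q$ involves only $R$, $c$ and $\delta$, and both $R$ and $S$ solve it. By the uniqueness part of the implicit function theorem, $S=R$ for small $\delta$. So $\widetilde Q=Q$, which proves Step 3.

\smallskip
Since $-\int_0^1N(s)\,ds=(\Lambda^2-1)/2+O(\delta)>0$, the existence theorem quoted in the introduction applies to $f$. The profile it provides must be $Q$. This proves part (a).

\smallskip
\underline{Step 4}: If $n=3$ and the choice \eqref{n3} is made, then \eqref{stable} holds.

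\underline{Proof of step 4}: We solve $L_+z=-Q$ with $z$ radial, using the same three regions. In the ball, $z$ is the regular solution of $(-\Delta+c)z=-1-\eps P$, with $z(0)$ free. Outside the layer, $z=(\beta-r/2)Q$, with $\beta$ free. In the layer, $z/q$ and $r^2(z'q-zq')$ satisfy the first line of \eqref{U} with $\lambda U_3$ replaced by $-1$.

Matching gives two linear equations for $(z(0),\beta)$. At $\delta=0$ they read
\[
b(R)\,z(R-)=-\eps P'(R)\,z(R+),\qquad (z'q-zq')(R+)=-\eps\,(z'P'-zP'')(R-).
\]
At $\eps=0$ we have $R=1$ and, outside the ball, $Q=e^{1-r}/r$, $q(1)=2$ and $q'(1)=-5$. The equations become
\[
z(1-)=0,\qquad 2z'(1+)+5z(1+)=0.
\]
This system is nonsingular, because $c_0>-\mu_1(1)$ and $2Q'(1)+5Q(1)=1$. Its solution is $z=-P$ for $r<1$ and $z=\frac12(3-r)Q$ for $r>1$.

So the system is also nonsingular for small $\eps$ and $\delta$, which means that $L_+$ has no radial kernel. By \eqref{sector} it has no kernel in the degrees $\ell\geq2$. In degree one the regular solutions of the radial equation are the multiples of $q$. This gives the first part of \eqref{stable}.

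Letting $\delta\to0$ and then $\eps\to0$,
\[
\int_0^\infty zQ\,r^2dr\ \longrightarrow\ \frac12\int_1^\infty(3-r)\,e^{2-2r}dr-\int_0^1P\,r^2dr=\frac38-\int_0^1P\,r^2dr.
\]
By \eqref{lim2}, $v_0$ is superharmonic, so $v_0\geq1$. The maximum principle for $-\Delta+c_0$ then gives $u_0\geq\lambda_0P$. Consequently
\[
\frac12=-v_0'(1)=\lambda_0\int_0^1u_0\,r^2dr\geq\frac{25}{16}\int_0^1P\,r^2dr.
\]
The limit above is therefore at least $3/8-8/25>0$. Since $z=-L_+^{-1}Q$, this is the second part of \eqref{stable}, and Theorem \ref{T3} is proved. \qed

\section{Appendix}

\underline{Part (a)}: Proof of \eqref{b1}. The number $b(r)$ is the mean of $t$ for the probability measure on $(1,\infty)$ proportional to $e^{-rt}(t^2-1)^{(n-3)/2}dt$, and $-b'(r)$ is its variance. Hence $b>1$ and $b'<0$. For $n\geq2$ the function $(t^2-1)^{(n-3)/2}$ is not integrable at infinity. So these measures escape to infinity as $r\to0$, and $b(0+)=\infty$.

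\medskip
\underline{Part (b)}: Proof of \eqref{b2}. Green's formula on $(1,\infty)$ for $K(\alpha r)$ and $K(\sigma r)$ gives
\[
\sigma b(\sigma)-\alpha b(\alpha)=\frac{\sigma^2-\alpha^2}{K(\alpha)K(\sigma)}\int_1^\infty K(\alpha r)K(\sigma r)\,r^{n-1}dr.
\]
Dividing by $\sigma-\alpha$ and letting $\sigma\to\alpha$ shows that $(rb)'>0$. The substitution $s=rt$ gives
\[
rb(r)=\frac{\int_r^\infty s\,e^{-s}(s^2-r^2)^{(n-3)/2}ds}{\int_r^\infty e^{-s}(s^2-r^2)^{(n-3)/2}ds}.
\]
As $r\to0$ the numerator tends to $(n-2)!$. The denominator tends to $(n-3)!$ if $n\geq3$, and to infinity if $n=2$. In both cases the quotient tends to $n-2$.

\end{document}
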